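\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^{n+1}}
\newcommand{\sN}{\mathbb{S}^{n}}
\newcommand{\KP}{\mathcal{K}^2_+}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ospan}{\operatorname{span}}
\newcommand{\Hess}{\operatorname{D}^2}
\renewcommand{\d}{\,\mathrm{d}}

\title{Non-uniqueness and flexibility in Christoffel--Minkowski problems for the principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that for $n\geq 3$ and $1\leq m\leq n-1$, a closed convex hypersurface in $\RN$ is not determined by its $m$th mean curvature as a function of the outer normal. This settles all remaining cases of a uniqueness question that goes back to Aleksandrov and Chern. Arbitrarily many non-congruent, real-analytic hypersurfaces can share one polynomial curvature function. Such families exist near every ellipsoid and, if $m\leq n-2$, near every convex body. The proof rests on an approximation theorem of Nash--Kuiper type, which also shows that solvability imposes no integral condition on the prescribed function.
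\end{abstract}

\section{Introduction}
How much of a closed convex hypersurface can be recovered from one of its curvature functions, given in terms of the outer normal? For the elementary symmetric functions of the principal \emph{radii} of curvature, this is the Christoffel--Minkowski problem. By the Aleksandrov--Fenchel--Jessen theorem, each of these functions determines the hypersurface up to translations \cite[Section 8.1]{Schneider}. Sufficient conditions for existence were found by Guan and Ma \cite{GuanMa}. For bodies of revolution, complete solutions were obtained by Brauner, Hofst\"atter, and Ortega-Moreno \cite{BHO} and by Mussnig and Ulivelli \cite{MU}. The latter authors decide solvability by means of integrals of the data over spherical caps, and they reconstruct the body from the same integrals.

The other half of this classical family of problems concerns the elementary symmetric functions of the principal \emph{curvatures}, such as the mean curvature and the scalar curvature. It was raised in the 1950s by Aleksandrov \cite{Aleksandrov} and Chern \cite{Chern}; see the account of B.~Guan and P.~Guan \cite{GuanGuan}. They proved existence when the data are invariant under a group without fixed points, and showed that Minkowski's integral condition is neither necessary nor sufficient. Sheng, Trudinger, and Wang \cite{STW} obtained existence for general data up to an exponential factor. See also \cite{GuanZhang}. Uniqueness is known for the Gauss curvature and for surfaces in $\R^3$ \cite{Aleksandrov,HartmanWintner,GWZ}. To the best of our knowledge, it has remained open in all other cases.

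\medskip

In this article, we show that uniqueness fails in every one of these cases, and that the number of solutions is unbounded. We also show that there is no integral obstruction to existence. Thus, neither of the two main features of the solution in \cite{MU} carries over to the general problem for the principal curvatures.

\subsection{The Uniqueness Problem}
Throughout, $n\geq 2$. For $h\in C^2(\sN)$ let
\[
W_h=\nabla^2h+hI,
\]
where $\nabla$ is the covariant derivative on the unit sphere $\sN$. At $z\in\sN$, this is a symmetric bilinear form on $z^\perp$. We denote by $\KP$ the set of convex bodies $K\subset\RN$ whose support function $h_K$ belongs to $C^2(\sN)$ and for which $W_K=W_{h_K}$ is positive definite. The eigenvalues of $W_K(z)$ are the principal radii of curvature at the boundary point with outer normal $z$. The \emph{$m$th mean curvature} at this point is
\[
H_m(K,z)=\sigma_m\big(W_K(z)^{-1}\big),
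\]
where $\sigma_m$ is the $m$th elementary symmetric function of the eigenvalues. Up to the factor $\binom nm$, it is the density of the area measure $S_{n-m}(K,\cdot)$ with respect to $S_n(K,\cdot)$.

\begin{theorem}\label{thm:main}
Let $n\geq 3$, $m\in\{1,\ldots,n-1\}$, and $N\geq 2$. Let $K\subset\RN$ be an arbitrary convex body if $m\leq n-2$, and an ellipsoid if $m=n-1$. Every Hausdorff neighborhood of $K$ contains pairwise non-congruent bodies $L_1,\ldots,L_N\in\KP$ with real-analytic boundaries such that
\[
H_m(L_1,z)=\cdots=H_m(L_N,z)
\]
for every $z\in\sN$. This common function is the restriction of a polynomial. If $K$ is origin-symmetric, then $L_1,\ldots,L_N$ can be chosen origin-symmetric.
\end{theorem}

Together with the classical results above, this shows that $H_m(K,\cdot)$ determines every $K\in\KP$ up to translations if and only if $m=n$ or $n=2$. The last assertion shows that uniqueness also fails in the setting of the existence theorem in \cite{GuanGuan}.

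\subsection{Flexibility}
Theorem~\ref{thm:main} is derived from a general approximation result. We call $K_1,\ldots,K_N\in\KP$ \emph{$m$-separated} if for every $z\in\sN$ and every $i$ there is an $m$-dimensional subspace $E\subset z^\perp$ such that
\[
\det\big(W_{K_i}(z)\vert_E\big)<\det\big(W_{K_j}(z)\vert_E\big)\qquad\text{for all } j\neq i.
\]
Here, $\vert_E$ denotes the restriction of a bilinear form. Geometrically, among the projections of the bodies onto $E+\ospan\{z\}$, that of $K_i$ has strictly the largest Gauss curvature at $z$. The condition is open in the $C^2$ topology, and it is void if $N=1$.

\begin{theorem}\label{thm:flex}
Let $m\in\{1,\ldots,n-1\}$ and $N\geq1$. Let $K_1,\ldots,K_N\in\KP$ be $m$-separated, let $R$ be the largest of their principal radii of curvature, and let $\psi\in C(\sN)$ satisfy $\psi>H_m(K_i,\cdot)$ for every $i$. For every $\varepsilon>0$ there are bodies $L_1,\ldots,L_N\in\KP$ with real-analytic boundaries and a polynomial $p$ such that
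\[
\|h_{L_i}-h_{K_i}\|_\infty<\varepsilon\quad\text{and}\quad H_m(L_i,\cdot)=p\quad\text{on }\sN
\]
for every $i$. Moreover,
\[
\tfrac12R^{-m}\leq p\leq\psi+\varepsilon\quad\text{on }\sN\qquad\text{and}\qquad\hm^n\big(\{z\in\sN: p(z)<\psi(z)-\varepsilon\}\big)<\varepsilon.
\]
If all $K_i$ are origin-symmetric and $\psi$ is even, then all $L_i$ can be chosen origin-symmetric.
\end{theorem}

The statement is in the spirit of the Nash--Kuiper theorem and of Gromov's $h$-principle \cite{Nash,Gromov}, since solutions of a strict inequality are approximated by solutions of an equation. Here, however, the solutions are analytic. For the mean curvature and $N=2$, the hypothesis says that $W_{K_1}-W_{K_2}$ is everywhere indefinite, and this is sharp up to the borderline case (see Section~\ref{se:sharp}).

The case $N=1$ has the following consequence for the existence problem.

\begin{corollary}\label{cor:integral}
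Let $m\in\{1,\ldots,n-1\}$. Let $\Theta\colon\sN\times(0,\infty)\to\R$ be a Borel function that is bounded on compact sets and continuous in its second variable. If the inequality
\[
\int_{\sN}\Theta(z,\psi(z))\d\hm^n(z)\geq0
\]
holds whenever $\psi=H_m(K,\cdot)$ with $K\in\KP$, then it holds for every positive $\psi\in C(\sN)$.
\end{corollary}

Hence, no non-trivial identity or inequality of this form is necessary for solvability. For the identities $\int z\,\psi(z)^{-s}\d\hm^n(z)=0$, this was shown in \cite{GuanGuan}. Obstructions of a different kind do exist. For example, $2+z_{n+1}$ is not an $m$th mean curvature, because $S_n(K,\cdot)$ and $S_{n-m}(K,\cdot)$ are both centered.

\medskip

Let us describe the mechanism behind Theorem~\ref{thm:flex}. The $m$th mean curvature is at least the Gauss curvature of each $(m+1)$-dimensional projection, with near equality where the boundary is almost flat in the remaining directions. Therefore, the values of the data along a fine net of great $m$-spheres bound every solution from above. Adding a tiny sum of flat ellipsoids to $K_i$ produces a matching bound from below. By separation, each body is controlled by its own pieces of the net. We let the data depend on the unknown bodies and conclude with Schauder's fixed point theorem.

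Separated families are then constructed in Section~\ref{se:nonuniqueness}. For $m\leq n-2$, we adapt the function $(x_1^2+x_2^2-x_3^2-x_4^2)/|x|$, which is well known to solve a linear elliptic equation in $\R^4\setminus\{o\}$ (see \cite{HNY}). A polyhedral relative of it is Aleksandrov's pair of four-dimensional boxes whose parallel facets do not fit into one another \cite{AleksandrovPolyhedra}. For $m=n-1$, we need in addition a corrugation in the sense of Nash, applied simultaneously to the ball and to its deformation.

\section{Preliminaries}
We refer to \cite{Schneider} for convex bodies and to \cite{GT} for elliptic equations. The orthogonal projection onto a linear subspace $U$ is denoted by $\Pi_U$.

\subsection{Support Functions}
The map $h\mapsto W_h$ is linear and vanishes on linear functions. A function $h\in C^2(\sN)$ is a support function if and only if $W_h\geq0$. A positive support function $h$ is Lipschitz with constant $\max h$.

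Let $g,h\in C^2(\sN)$, let $U\subseteq\RN$ be a linear subspace, and let $z\in U\cap\sN$ with $g(z)>0$. If the restriction of $h/g$ to $U\cap\sN$ has a local maximum $\mu$ at $z$, then
\begin{equation}\label{eq:touch}
W_h(z)\leq\mu\,W_g(z)\qquad\text{on } U\cap z^\perp.
\end{equation}
Indeed, $h-\mu g$ has the local maximum $0$ along every great circle in $U$ through $z$. At a local minimum, the reverse inequality holds.

\subsection{The Curvature Function}
Fix $m\in\{1,\ldots,n-1\}$. For a positive definite $n\times n$ matrix $A$ and an $m$-dimensional subspace $E\subset\R^n$, set
\[
F(A)=\sigma_m(A^{-1})^{-\frac1m}=\left(\frac{\sigma_n(A)}{\sigma_{n-m}(A)}\right)^{\frac1m}\qquad\text{and}\qquad D_E(A)=\det(A\vert_E)^{\frac1m}.
\]
Thus, $F(W_K)=H_m(K,\cdot)^{-1/m}$. The function $F$ is real-analytic, orthogonally invariant, and homogeneous of degree one, and its derivative $(F^{ij})$ is positive definite. It is concave by the Marcus--Lopes inequality \cite{MarcusLopes}. Concavity and homogeneity imply that $\sum_iF^{ii}(A)\geq F(I)$.

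\begin{lemma}\label{le:limit}
We have $F(A)\leq D_E(A)$ and
\[
\lim\nolimits_{t\to\infty}F(A+t\,\Pi_{E^\perp})=D_E(A).
\]
The convergence is uniform for all $E$ and for $A$ in a compact set of positive definite matrices.
\end{lemma}
\begin{proof}
By block inversion, $(A+t\,\Pi_{E^\perp})^{-1}$ converges to $(A\vert_E)^{-1}\oplus0$, which gives the limit. The convergence is monotone increasing. This yields the inequality and, by Dini's theorem, the uniformity.
\end{proof}

In particular, the extreme eigenvalues of $A$ satisfy
\begin{equation}\label{eq:min_eigen}
F(A)^m\leq\lambda_{\min}(A)\,\lambda_{\max}(A)^{m-1}.
\end{equation}

\subsection{An Auxiliary Equation}
As in the $L_p$ theory with large $p$ \cite{HuMaShen}, a superlinear power of the support function restores the comparison principle. The estimates below are standard (cf.\ \cite{GuanGuan,STW}). We include the proof because the precise form of \eqref{eq:C2} matters.

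\begin{lemma}\label{le:aux}
For every positive $q\in C^\infty(\sN)$ there is a unique positive $h=h[q]\in C^\infty(\sN)$ with $W_h>0$ and
\[
F(W_h)=q\,h^2.
\]
It has the following properties.
\begin{enumerate}
\item[(i)] $\|\log h[q]-\log h[\tilde q]\|_\infty\leq\|\log q-\log\tilde q\|_\infty$.
\item[(ii)] If $\lambda=W_h(z)(u,u)$ is maximal among all $z\in\sN$ and all unit vectors $u\in z^\perp$, then at $z$,
\begin{equation}\label{eq:C2}
\lambda\left(\frac2h+\frac{F(I)}{F(W_h)}\right)\leq3+2\frac{|\nabla h|^2}{h^2}-\nabla^2\log q\,(u,u).
\end{equation}
\item[(iii)] A bound on $\|\log q\|_{C^2}$ yields bounds on $W_h^{-1}$ and on $\|h\|_{C^{2,\alpha}}$ for some $\alpha\in(0,1)$ that depends only on this bound and $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ and $\tilde h$ be solutions for $q$ and $\tilde q$. At a point where $h/\tilde h$ attains its maximum $\mu$, inequality \eqref{eq:touch} gives $qh^2\leq\mu\tilde q\tilde h^2$, that is, $\mu\leq\tilde q/q$. This proves (i) and uniqueness. Comparing with $\tilde h\equiv1$ and $\tilde q\equiv F(I)$, we obtain a bound on $|\log h|$, and hence on $|\nabla h|$.

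For (ii), write $W=W_h$ and $\Psi=F(W)$, and choose an orthonormal basis of $z^\perp$ that diagonalizes $W$ and starts with $u$. On the sphere, $\nabla_{ii}W_{11}=\nabla_{11}W_{ii}+W_{11}-W_{ii}$. By maximality and the concavity of $F$,
\[
0\geq\sum\nolimits_iF^{ii}\nabla_{ii}W_{11}\geq\nabla_{11}\Psi+\lambda F(I)-\Psi.
\]
Inequality \eqref{eq:C2} follows, since
\[
\frac{\nabla_{11}\Psi}{\Psi}\geq\nabla_{11}\log\Psi\geq\nabla_{11}\log q+2\left(\frac\lambda h-1-\frac{|\nabla h|^2}{h^2}\right).
\]

By \eqref{eq:C2} and \eqref{eq:min_eigen}, the eigenvalues of $W_h$ lie between positive constants. The equation is therefore uniformly elliptic and concave, and (iii) follows from the Evans--Krylov theorem \cite[Theorem 17.14]{GT}.

Finally, we apply the method of continuity to the data $F(I)^{1-s}q^s$ with $s\in[0,1]$. Closedness follows from (iii) and Schauder estimates. The linearized operator $\varphi\mapsto\sum F^{ij}(W_\varphi)_{ij}-2qh\varphi$ maps the positive function $h$ to $-qh^2<0$. It is thus injective by the maximum principle, and hence invertible, which gives openness.
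\end{proof}

\section{Approximation by Bodies with Equal Curvatures}
In this section, we prove Theorem~\ref{thm:flex} and Corollary~\ref{cor:integral}. Let $K_1,\ldots,K_N\in\KP$ be $m$-separated. After translating the bodies, we may assume that the functions $h_i=h_{K_i}$ are positive.

\subsection{Nets of Great Subspheres}
For an $(m+1)$-dimensional subspace $U\subset\RN$ and $z\in U\cap\sN$, we write
\[
d_i(z,U)=D_{U\cap z^\perp}\big(W_{h_i}(z)\big).
\]
The following lemma is a maximum principle that uses only finitely many great $m$-spheres. It is essential that they do not depend on $h$.

\begin{lemma}\label{le:net}
There is $c>0$ with the following property. For every $\eta>0$ there exists a finite set $\mathcal U$ of $(m+1)$-dimensional subspaces such that for every $i$ and every positive $h\in C^2(\sN)$ with $W_h>0$, there are $U\in\mathcal U$, $z\in U\cap\sN$, and $\mu>0$ satisfying
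\begin{enumerate}
\item[(a)] $d_j(z,U)\geq e^c\,d_i(z,U)$ for all $j\neq i$,
\item[(b)] $e^{-\eta}\max(h/h_i)\leq\mu\leq h(z)/h_i(z)$,
\item[(c)] $F(W_h(z))\leq e^\eta\mu\,d_i(z,U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By separation and compactness, there is $c>0$ such that for every $i$ and $z_0\in\sN$, some subspace $U_0\ni z_0$ satisfies $d_j(z_0,U_0)\geq e^{2c}d_i(z_0,U_0)$ for all $j\neq i$. By uniform continuity, there is $r>0$ such that (a) then holds whenever $|z-z_0|+\|\Pi_U-\Pi_{U_0}\|\leq r$.

Given $\eta$, fix $\kappa>0$ with $W_{h_i}+\kappa I\leq e^\eta W_{h_i}$ for every $i$. For a small $s>0$, let $\mathcal U$ be a finite $s$-net in the Grassmannian with respect to the distance $\|\Pi_U-\Pi_{U'}\|$. In the rest of this proof, $C$ denotes constants that depend only on $h_1,\ldots,h_N$.

Let $h/h_i$ attain its maximum $\Lambda$ at $z_0$, and choose $U_0$ as above. There are $U\in\mathcal U$ with $\|\Pi_U-\Pi_{U_0}\|\leq s$ and $z_1\in U\cap\sN$ with $|z_1-z_0|\leq2s$. Since $h$ is a support function, $h/h_i$ is Lipschitz with constant $C\Lambda$. Hence, $h(z_1)/h_i(z_1)\geq(1-Cs)\Lambda$. The function
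\[
\tilde h=h_i+\tfrac\kappa2|\cdot-z_1|^2=h_i+\kappa\big(1-\langle\cdot,z_1\rangle\big)
\]
satisfies $W_{\tilde h}=W_{h_i}+\kappa I$. Let $\mu$ be the maximum of $h/\tilde h$ on $U\cap\sN$, attained at $z$. Then
\[
(1-Cs)\Lambda\leq\mu\leq\frac{\Lambda\,h_i(z)}{h_i(z)+\frac\kappa2|z-z_1|^2},
\]
and therefore $\kappa|z-z_1|^2\leq Cs$. If $s$ is small enough, independently of $h$, we obtain (a) and the first inequality in (b). The second one holds because $\tilde h\geq h_i$. Finally, Lemma~\ref{le:limit} and \eqref{eq:touch} give
\[
F(W_h(z))\leq D_{U\cap z^\perp}(W_h(z))\leq\mu\,D_{U\cap z^\perp}(W_{\tilde h}(z))\leq e^\eta\mu\,d_i(z,U).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flex}}
Set $f_0=\psi^{-1/m}$, so that $f_0<F(W_{h_i})$ for every $i$. Let $c$ be as in Lemma~\ref{le:net}, and let $\delta\in(0,\frac c4]$ be so small that
\begin{equation}\label{eq:delta}
f_0\leq e^{-2\delta}F(W_{h_i})\qquad\text{and}\qquad2e^{2\delta}<2+e^{-4\delta}\,\frac{F(I)\min h_i}{R}
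\end{equation}
for every $i$. Put $\eta=\delta/4$, and let $\mathcal U$ be the corresponding set from Lemma~\ref{le:net}.

\medskip

\emph{Step 1: The data.} Since $m<n$, the union $\Sigma$ of the spheres $U\cap\sN$ with $U\in\mathcal U$ is a compact null set. Choose an even, continuous $\chi\colon\sN\to[0,1]$ with $\chi=1$ on $\Sigma$ and $\hm^n(\{\chi\neq0\})<\varepsilon$. For $\tau>0$, the function
\[
g(z)=\tau\sum_{U\in\mathcal U}\sqrt{|\Pi_{U^\perp}z|^2+\tau^4|z|^2}
\]
is the support function of a sum of ellipsoids. It tends to zero uniformly on $\sN$ as $\tau\to0^+$, whereas $W_g(z)\geq\tau^{-1}\Pi_{U^\perp}$ for $U\in\mathcal U$ and $z\in U\cap\sN$. Set
\[
F_i=\min\{F(W_{h_i+g}),R\}.
\]
We have $F(W_{h_i})\leq d_i\leq R$, and hence $F_i\geq F(W_{h_i})$. By Lemma~\ref{le:limit}, we can fix $\tau$ such that for every $i$,
\begin{equation}\label{eq:tau}
h_i+g\leq e^\eta h_i\qquad\text{and}\qquad F_i(z)\geq e^{-\eta}d_i(z,U)\quad\text{for } U\in\mathcal U,\ z\in U\cap\sN.
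\end{equation}

Let $X$ be the set of all tuples $v=(v_1,\ldots,v_N)$ of support functions with $e^{-\delta}h_i\leq v_i\leq e^\delta h_i$. This is a compact, convex subset of $C(\sN)^N$. For $v\in X$, define
\[
\tilde f[v]=(1-\chi)f_0+\chi\min_{1\leq j\leq N}F_j\,\frac{v_j^2}{h_j^2}.
\]
These functions form a compact family of positive continuous functions. For a positive integer $\ell$, let
\[
p[v](z)=c_\ell\int_{\sN}\big(1+\langle z,w\rangle\big)^\ell\,\tilde f[v](w)^{-m}\d\hm^n(w)\qquad\text{and}\qquad f[v]=p[v]^{-\frac1m},
\]
where $c_\ell$ normalizes the kernel to have integral one. The kernels form an approximate identity, so we can fix $\ell$ such that
\begin{equation}\label{eq:smoothing}
e^{-\eta}\tilde f[v]\leq f[v]\leq e^\eta\tilde f[v]
\end{equation}
for all $v\in X$. Each $p[v]$ is a polynomial, and $v\mapsto\log f[v]$ is a Lipschitz map from $X$ to $C^2(\sN)$. By the first condition in \eqref{eq:delta},
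\begin{equation}\label{eq:f_bounds}
f_0\leq\tilde f[v]\leq F_i\,\frac{v_i^2}{h_i^2}\qquad\text{for every } i.
\end{equation}

\medskip

\emph{Step 2: A self-map.} For smooth $v\in X$, we use Lemma~\ref{le:aux} to define $Tv$ by $(Tv)_i=h\big[f[v]/v_i^2\big]$. We claim that $Tv\in X$. Fix $i$ and write $h=(Tv)_i$, so that
\begin{equation}\label{eq:T}
F(W_h)=f[v]\,\frac{h^2}{v_i^2}.
\end{equation}
By \eqref{eq:smoothing} and \eqref{eq:f_bounds},
\begin{equation}\label{eq:F_upper}
F(W_h)\leq e^\eta F_i\,\frac{h^2}{h_i^2}\qquad\text{on }\sN.
\end{equation}
At a point where $h/(h_i+g)$ attains its minimum $\mu_0$, we have $W_h\geq\mu_0W_{h_i+g}$ and $h\leq e^\eta\mu_0h_i$. Thus, $\mu_0F_i\leq e^{3\eta}\mu_0^2F_i$ at this point. It follows that $\mu_0\geq e^{-3\eta}$, and so $h\geq e^{-\delta}h_i$.

For the upper bound, let $U$, $z$, and $\mu$ be given by Lemma~\ref{le:net}. For $j\neq i$, it follows from \eqref{eq:tau}, (a), and $c\geq4\delta$ that at $z$,
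\[
F_j\,\frac{v_j^2}{h_j^2}\geq e^{-\eta+c-2\delta}d_i(z,U)\geq e^{-\eta}d_i(z,U)\frac{v_i^2}{h_i^2}.
\]
By \eqref{eq:tau}, the inequality between the outer terms also holds for $j=i$. Since $\chi(z)=1$, we infer from (c), \eqref{eq:T}, \eqref{eq:smoothing}, and (b) that
\[
e^\eta\mu\,d_i(z,U)\geq F(W_h(z))\geq e^{-2\eta}d_i(z,U)\frac{h(z)^2}{h_i(z)^2}\geq e^{-2\eta}\mu^2d_i(z,U).
\]
Hence, $\mu\leq e^{3\eta}$, and (b) gives $h\leq e^{4\eta}h_i=e^\delta h_i$. This proves the claim.

\medskip

\emph{Step 3: Second derivatives.} For $M>0$, let $X_M$ be the set of smooth $v\in X$ with $W_{v_i}\leq MI$ for every $i$. It is convex, and it is non-empty for large $M$. Let $v\in X_M$ and $h=(Tv)_i$, and let $\lambda$ be the largest eigenvalue of $W_h$ on $\sN$. We have
\[
\nabla^2\log v_i\leq\frac{W_{v_i}}{v_i}\leq\frac{M}{v_i}I.
\]
By Step 2 and \eqref{eq:F_upper}, also $e^{-\delta}h_i\leq h\leq e^{2\delta}v_i$ and $F(W_h)\leq e^{3\delta}R$. Multiplying \eqref{eq:C2} by $h$, we therefore obtain
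\[
\lambda\left(2+e^{-4\delta}\,\frac{F(I)\min h_i}{R}\right)\leq C+2e^{2\delta}M.
\]
The constant $C$ accounts for $h$, $|\nabla h|^2/h$, and $\nabla^2\log f[v]$, and it depends neither on $v$ nor on $M$. By the second condition in \eqref{eq:delta}, we have $\lambda\leq M$ if $M$ is large enough. We fix such an $M$, so that $T(X_M)\subseteq X_M$.

\medskip

\emph{Step 4: The fixed point.} By Lemma~\ref{le:aux}~(i), the map $T$ is Lipschitz with respect to the uniform norm. It thus extends to a continuous self-map of the closure of $X_M$ in $X$, which is compact and convex. By Schauder's theorem \cite[Theorem 11.1]{GT}, the extension has a fixed point $v$.

Let $v^{(\nu)}\in X_M$ converge to $v$. This sequence is bounded in $C^2$, so Lemma~\ref{le:aux}~(iii) applies uniformly to $Tv^{(\nu)}$. Since $Tv^{(\nu)}\to v$, we conclude that $v_i\in C^{2,\alpha}(\sN)$, that $W_{v_i}>0$, and that we may pass to the limit in \eqref{eq:T}. This gives
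\[
F(W_{v_i})=f[v]\qquad\text{for every } i.
\]
The right side is real-analytic. By Schauder estimates and \cite{Morrey}, so are the functions $v_i$. They are therefore the support functions of bodies $L_i\in\KP$ with real-analytic boundaries, and $H_m(L_i,\cdot)=p$ with $p=p[v]$.

By \eqref{eq:smoothing} and \eqref{eq:f_bounds}, we have $e^{-3m\delta}R^{-m}\leq p\leq e^{m\eta}\psi$ on $\sN$, and $p\geq e^{-m\eta}\psi$ wherever $\chi=0$. As $v\in X$, all asserted estimates hold if $\delta$ was chosen small enough. In the symmetric case, $T$ preserves evenness by the uniqueness in Lemma~\ref{le:aux}, and we use only even tuples.\qed

\subsection{Proof of Corollary~\ref{cor:integral}}
Let $\psi\in C(\sN)$ be positive. We apply Theorem~\ref{thm:flex} with $N=1$ to a sufficiently large ball and let $\varepsilon\to0^+$. This yields $m$th mean curvatures that lie between fixed positive constants and converge to $\psi$ in measure. A subsequence converges almost everywhere, and the statement follows by dominated convergence.\qed

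\section{Non-Uniqueness}\label{se:nonuniqueness}
It remains to find separated families. We obtain them from a single infinitesimal deformation.

\subsection{Saddle Pairs}
For $K\in\KP$, $\phi\in C^2(\sN)$, and a subspace $E\subset z^\perp$, consider the \emph{relative trace}
\[
\tr_E(K,\phi,z)=\tr\big((W_K(z)\vert_E)^{-1}\,W_\phi(z)\vert_E\big).
\]
We call $(K,\phi)$ an \emph{$m$-saddle pair} if for every $z\in\sN$, this quantity takes both positive and negative values as $E$ ranges over the $m$-dimensional subspaces of $z^\perp$. Equivalently, among the eigenvalues of $W_\phi$ relative to $W_K$, the $m$ largest have a positive sum and the $m$ smallest have a negative sum.

If $h$ is extended to $\RN$ with homogeneity one, then $W_h(z)$ is the form induced by $\Hess h(z)$ on $\RN/\ospan\{z\}$. Consequently, if $(K,\phi)$ is an $m$-saddle pair, then so is $(\vartheta K,\phi\circ\vartheta^{\top})$ for every $\vartheta\in\operatorname{GL}(n+1)$.

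\begin{lemma}\label{le:parabola}
Let $(K,\phi)$ be an $m$-saddle pair and $N\geq2$. Every Hausdorff neighborhood of $K$ contains $m$-separated bodies $K_1,\ldots,K_N\in\KP$ with pairwise different mean widths. They can be chosen origin-symmetric if $h_K$ and $\phi$ are even.
\end{lemma}
\begin{proof}
The sphere is compact and the Grassmannians are connected. After multiplying $\phi$ by a constant, we may thus assume that $E\mapsto\frac1m\tr_E(K,\phi,z)$ attains every value in $[-2,2]$ for every $z$, and that $\int\phi\d\hm^n\geq0$. Let $t_j=j/N$. For small $s>0$, define $K_j\in\KP$ by
\[
h_{K_j}=h_K+s\,(t_j\phi+t_j^2h_K).
\]
The mean widths of these bodies increase strictly with $j$. Given $z$ and $i$, choose $E$ with $\frac1m\tr_E(K,\phi,z)=-2t_i$. Then
\[
\log D_E(W_{K_j}(z))=\log D_E(W_K(z))+s\big((t_j-t_i)^2-t_i^2\big)+O(s^2),
\]
uniformly in $z$ and $E$. For small $s$, this expression is strictly smallest when $j=i$.
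\end{proof}

\subsection{The Case $m\leq n-2$}
\begin{lemma}\label{le:seed_low}
Let $1\leq m\leq n-2$. For every $K\in\KP$ there is an even $\phi\in C^\infty(\sN)$ such that $(K,\phi)$ is an $m$-saddle pair.
\end{lemma}
\begin{proof}
For $x=(x',x'')\in\R^2\times\R^2$, write $|x'|=r\cos\theta$ and $|x''|=r\sin\theta$, and consider the smooth function
\[
Q(x)=\frac{|x'|^2-|x''|^2}{1+\sqrt{1+|x|^2}}=g(r)\cos2\theta,\qquad g(r)=\sqrt{1+r^2}-1.
\]
Put $w=g/r^2$ and $\gamma=rg'/g=1+(1+r^2)^{-1/2}\in(1,2]$. If $x'$ and $x''$ are non-zero, then the directions $u_+$ and $u_-$ of rotation in the two planes are eigenvectors of $\Hess Q(x)$, with eigenvalues
\[
w\big(2+(\gamma-2)\cos2\theta\big)\geq w\qquad\text{and}\qquad w\big(-2+(\gamma-2)\cos2\theta\big)\leq-w.
\]
In the polar frame for $(r,\theta)$, the remaining $2\times2$ block has the diagonal entries $g''\cos2\theta$ and $w(\gamma-4)\cos2\theta$. Their product is non-positive, and hence so is the determinant of the block. Thus, $\Hess Q(x)$ has at most two positive and at most two negative eigenvalues.

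Let $\bar z\in\R^4$ consist of the first four coordinates of $z\in\RN$. For $\varepsilon\in(0,1]$, let $\phi$ be the restriction to $\sN$ of $z\mapsto\varepsilon Q(\bar z/\varepsilon)$, and let $B(z)$ be the restriction to $z^\perp$ of the Euclidean Hessian of this function. With $x=\bar z/\varepsilon$, we have
\[
W_\phi(z)=B(z)+\varepsilon\big(g(r)-rg'(r)\big)\cos(2\theta)\,I,\qquad|g-rg'|\leq1.
\]
The unit vectors $u_\pm$ belong to $z^\perp$, and
\[
\pm B(z)(u_\pm,u_\pm)\geq\frac w\varepsilon=\frac{1}{\varepsilon+\sqrt{\varepsilon^2+|\bar z|^2}}\geq\frac13.
\]
Moreover, $B(z)$ has at most two positive and at most two negative eigenvalues. If $W_K\leq RI$, then the eigenvalues $b_1\leq\cdots\leq b_n$ of $B(z)$ relative to $W_K(z)$ therefore satisfy
\[
b_1\leq-\tfrac1{3R},\qquad b_{n-2}\leq0,\qquad b_3\geq0,\qquad b_n\geq\tfrac1{3R}.
\]
By continuity, this holds for all $z\in\sN$. Since $m\leq n-2$, the sum of the $m$ largest eigenvalues is at least $\frac1{3R}$, and that of the $m$ smallest is at most $-\frac1{3R}$. Passing from $B$ to $W_\phi$ changes these sums by $O(\varepsilon)$, so any small $\varepsilon$ will do.
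\end{proof}

\subsection{The Case $m=n-1$}
Let $n\geq3$ and $a=n-2$. We write
\[
z=(\omega\cos\theta,\ \sin\theta\cos\beta,\ \sin\theta\sin\beta)\qquad\text{with }\omega\in\mathbb S^{a},\ \theta\in[0,\tfrac\pi2],\ \beta\in\R/2\pi\mathbb Z.
\]
For $\theta\in(0,\frac\pi2)$, the space $z^\perp$ is the orthogonal sum of the lines spanned by the unit coordinate vectors $e_\theta$ and $e_\beta$ and of the $a$-dimensional space $V$ tangent to $\mathbb S^a$. We use the variable
\[
t=1-(a+1)\sin^2\theta\in[-a,1],
\]
which is an even polynomial in $z$. If $\phi=P(t)$ with $P\in C^2([-a,1])$, then $W_\phi$ is diagonal with respect to this splitting. Its eigenvalues on $e_\theta$, $e_\beta$, and $V$ are, respectively,
\begin{align}\label{eq:eigenvalues}
\begin{split}
\rho&=\phi+\phi_{\theta\theta}=P-2(a-1+2t)P'+4(1-t)(a+t)P'',\\
\zeta&=\phi+\phi_\theta\cot\theta=P-2(a+t)P',\\
\xi&=\phi-\phi_\theta\tan\theta=P+2(1-t)P'.
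\end{split}
\end{align}
By continuity, these are also the eigenvalues for $\theta\in\{0,\frac\pi2\}$. Omitting one eigenvalue at a time, we obtain three traces of $W_\phi$ on hyperplanes of $z^\perp$, namely
\[
T_1=\zeta+a\xi,\qquad T_2=\rho+a\xi,\qquad T_3=\rho+\zeta+(a-1)\xi=T_1+T_2-(a+1)\xi.
\]
We first find a function for which these traces have different signs outside a thin zone, and for which the defect inside the zone is controlled.

\begin{lemma}\label{le:profile}
There are $P\in C^2([-a,1])$ and $t_0\in(-a,0)$ such that
\begin{enumerate}
\item[(i)] $T_3<0<T_1$ on $[0,1]$,
\item[(ii)] $T_1<0<T_2$ on $[-a,t_0]$,
\item[(iii)] $\xi>0$, $T_2>\max\{T_1,0\}$, and $4T_1T_2<(a+1)^2\xi^2$ on $[t_0,0]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_*=-8e^{10}$ and
\[
y_1(t)=\begin{cases}e^{-t}&\text{if }t\geq0,\\1-t&\text{if }-8\leq t\leq0,\\|t|\,w(t)&\text{if }t_*\leq t\leq-8,\end{cases}\qquad\text{where } w(t)=\frac18\Big(9-\log\frac{|t|}8\Big).
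\]
This is a $C^1$ function with $y_1(t_*)<0<y_1'(t_*)$. We extend it to a bounded $C^1$ function on $\R$ that is non-decreasing on $(-\infty,t_*]$. The only zero of $y_1+2t$ is $t=-1$, and $1+y_1'$ vanishes on $[-8,0]$. Hence,
\[
k_1=-\frac{1+y_1'}{y_1+2t}
\]
defines a continuous function on $\R$. On $[t_*,-8]$ we have $w\leq\frac98$ and
\[
k_1=\frac{\frac98-w}{|t|(2-w)},\qquad4k_1y_1=\frac{4w(\frac98-w)}{2-w}\leq1,
\]
where the inequality holds because $4w^2-\frac{11}2w+2$ has no real root. Altogether, $k_1\leq0$ for $t\geq0$, $k_1\geq0$ for $t\leq0$, and $4k_1y_1\leq1$ on $\R$.

For small $\varepsilon>0$, set $y(t)=\varepsilon y_1(t/\varepsilon)$, $k(t)=k_1(t/\varepsilon)/\varepsilon$, $t_0=\varepsilon t_*$, and
\[
P(t)=(y(t)+2t)\exp\Big(\int_0^tk(s)\d s\Big).
\]
Since $(y+2t)k=-(1+y')$, we obtain $P'=\exp(\int_0^tk)>0$. In particular, $P$ is of class $C^2$ and $P''=kP'$. By \eqref{eq:eigenvalues},
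\begin{align*}
\xi/P'&=y+2,&T_2/P'&=(a+1)y+2(1-t)+4(1-t)(a+t)k,\\
T_1/P'&=(a+1)y,&T_3/P'&=(a+1)y-2(a+t)+4(1-t)(a+t)k.
\end{align*}
We have $y=O(\varepsilon)$ uniformly, $y>0$ on $[0,1]$, and $y<0$ on $[-a,t_0]$. Together with the sign of $k$, this gives (i), (ii), and the first two inequalities in (iii) for small $\varepsilon$. Finally, on $[t_0,0]$,
\[
\frac{4T_1T_2}{(P')^2}=16(a+1)(1-t)(a+t)ky+O(\varepsilon)\leq4a(a+1)+O(\varepsilon),
\]
whereas $(a+1)^2\xi^2/(P')^2=4(a+1)^2+O(\varepsilon)$.
\end{proof}

We now remove the defect by corrugating both the ball and the function.

\begin{lemma}\label{le:seed_top}
If $n\geq3$, then every Hausdorff neighborhood of the unit ball contains an origin-symmetric $K\in\KP$ that forms an $(n-1)$-saddle pair with some even function.
\end{lemma}
\begin{proof}
Let $\phi=P(t)$ and $J=[t_0,0]$ be given by Lemma~\ref{le:profile}.

\medskip

\emph{Step 1: The direction.} We claim that there is a smooth $\gamma\colon J\to(0,\frac\pi2)$ such that $Y=T_1\cos^2\gamma+T_2\sin^2\gamma$ satisfies
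\begin{equation}\label{eq:Y}
Y>0\qquad\text{and}\qquad Y^2-(a+1)\xi Y+T_1T_2<0.
\end{equation}
For fixed $t$, these conditions define an open subinterval of $(T_1,T_2)$. By Lemma~\ref{le:profile}~(iii), it contains $\sqrt{T_1T_2}$ if $T_1>0$, and all small positive numbers if $T_1\leq0$. The admissible angles thus form a non-empty interval, and each of them remains admissible for nearby $t$. A partition of unity proves the claim.

Let $u=\cos\gamma\,e_\theta+\sin\gamma\,e_\beta$, $u'=-\sin\gamma\,e_\theta+\cos\gamma\,e_\beta$, and $\mu=W_\phi(u,u')$. Then
\[
W_\phi(u',u')=Y-a\xi,\qquad W_\phi(u,u)=T_3+\xi-Y,\qquad\mu^2=(T_2-Y)(Y-T_1).
\]
For $b>-1$ and $s\in\R$, consider the forms
\begin{equation}\label{eq:forms}
A=I+b\,u\otimes u\qquad\text{and}\qquad B=W_\phi+s\,u\otimes u.
\end{equation}
Let $V'$ be a subspace of codimension one in $V$. On the hyperplanes
\[
\ospan\{u'\}+V,\qquad\ospan\{u,u'\}+V',\qquad\ospan\{u-\tfrac\mu Yu'\}+V,
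\]
the traces of $B$ relative to $A$ are, respectively,
\[
Y,\qquad\frac{s+T_3-b(\xi-Y)}{1+b},\qquad\frac{s+a\xi b+T_1T_2/Y}{1+b+\mu^2/Y^2}.
\]
The first of them is positive. Therefore, both signs occur provided that
\begin{equation}\label{eq:G}
s<G(t,b):=\max\Big\{b(\xi-Y)-T_3,\ -a\xi b-\frac{T_1T_2}Y\Big\}.
\end{equation}
The function $G$ is continuous, and it is convex in $b$. By Lemma~\ref{le:profile}~(i) and (ii), we have $G(t,0)>0$ near both endpoints of $J$.

\medskip

\emph{Step 2: The oscillation.} We equip the circle $\R/2\pi\mathbb Z$, with variable $\tau$, with its uniform probability measure. For small $\kappa>0$, let $b_0>-1$ be a smooth function on the circle that has mean zero and satisfies $b_0\leq-1+\kappa$ outside an arc of measure $\kappa$. Its integral is $1+O(\kappa)$ over the arc and $-1+O(\kappa)$ over the complement. Use the first entry of the maximum in \eqref{eq:G} on the arc and the second one on the complement. This shows that the mean of $G(t,b_0(\cdot))$ is at least
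\[
(a+1)\xi-Y-\frac{T_1T_2}Y+O(\kappa).
\]
By \eqref{eq:Y}, we can fix $\kappa$ such that this is positive for all $t\in J$.

Choose a smooth $\chi\colon J\to[0,1]$ that vanishes near the endpoints and equals $1$ wherever $G(t,0)\leq0$. Set $b(t,\tau)=\chi(t)b_0(\tau)$, and let $\bar G(t)$ be the mean of $G(t,b(t,\cdot))$. Where $\chi=1$, we have just seen that $\bar G>0$. Elsewhere, Jensen's inequality gives $\bar G(t)\geq G(t,0)>0$. Hence, the continuous function
\[
s(t,\tau)=G(t,b(t,\tau))-\bar G(t)
\]
satisfies \eqref{eq:G}, has mean zero in $\tau$, and vanishes for $t$ near the endpoints of $J$. After a slight mollification in both variables, $s$ is smooth and retains these three properties.

\medskip

\emph{Step 3: The corrugation.} On the zone $\{t\in J\}$, where $\theta\in(0,\frac\pi2)$, define the phase
\[
\varphi=\beta+\int\frac{\cot\gamma}{\sin\theta}\d\theta\in\R/2\pi\mathbb Z.
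\]
Its gradient is $\nabla\varphi=u/(\sin\theta\sin\gamma)$, so $|\nabla\varphi|$ depends only on $t$. Since $b$ and $s$ have mean zero, there are unique smooth functions $p_1(t,\tau)$ and $p_2(t,\tau)$, periodic and of mean zero in $\tau$, with
\[
|\nabla\varphi|^2\,\partial_\tau^2p_1=b\qquad\text{and}\qquad|\nabla\varphi|^2\,\partial_\tau^2p_2=s.
\]
They vanish for $t$ near the endpoints of $J$. For an even integer $\nu>0$, set
\[
h_\nu=1+\nu^{-2}p_1(t,\nu\varphi)\qquad\text{and}\qquad\phi_\nu=\phi+\nu^{-2}p_2(t,\nu\varphi)
\]
on the zone, and $h_\nu=1$, $\phi_\nu=\phi$ elsewhere. These are even $C^2$ functions on $\sN$, and $h_\nu\to1$ uniformly. On the zone,
\[
W_{h_\nu}=I+b(t,\nu\varphi)\,u\otimes u+O(\nu^{-1}),\qquad W_{\phi_\nu}=W_\phi+s(t,\nu\varphi)\,u\otimes u+O(\nu^{-1}).
\]
The leading terms range over a compact set of pairs \eqref{eq:forms} with $A>0$ that satisfy \eqref{eq:G}. For large $\nu$, the function $h_\nu$ is therefore the support function of some $K\in\KP$, and the relative traces of $(K,\phi_\nu)$ on hyperplanes take both signs at every point of the zone. Outside the zone, the same holds by Lemma~\ref{le:profile}~(i) and (ii).
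\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix an open Hausdorff neighborhood of $K$. It contains a body $K'\in\KP$ that belongs to an $m$-saddle pair $(K',\phi)$. For $m\leq n-2$, this follows from the density of $\KP$ and Lemma~\ref{le:seed_low}. For $m=n-1$, it follows from Lemma~\ref{le:seed_top} and the invariance of saddle pairs under linear maps and translations. If $K$ is origin-symmetric, then $h_{K'}$ and $\phi$ can be chosen even.

By Lemma~\ref{le:parabola}, the neighborhood contains $m$-separated bodies $K_1,\ldots,K_N$ with pairwise different mean widths, which are origin-symmetric if $K$ is. We apply Theorem~\ref{thm:flex} with a large constant $\psi$. If $\varepsilon$ is small enough, then $L_1,\ldots,L_N$ lie in the given neighborhood and still have pairwise different mean widths. In particular, no two of them are congruent.\qed

\section{Further Discussion}
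\subsection{Sharpness}\label{se:sharp}
Suppose that $K_1,K_2\in\KP$ can be approximated by pairs $L_1,L_2\in\KP$ with $H_m(L_1,\cdot)=H_m(L_2,\cdot)$. Then $W_{K_1}-W_{K_2}$ is nowhere definite. For $m=1$, this differs from the hypothesis of Theorem~\ref{thm:flex} only at points where the difference is singular and semidefinite.

Indeed, assume that $W_{K_1}(z_0)>W_{K_2}(z_0)+\kappa I$ with $\kappa>0$. For a suitable linear function $l$, the quotient $(h_{K_1}-h_{K_2}-\kappa-l)/\langle\cdot,z_0\rangle$ has a strict local minimum at $z_0$. If $L_1$ and $L_2$ are close enough to $K_1$ and $K_2$, then the corresponding quotient has a local minimum nearby. There, \eqref{eq:touch} gives $W_{L_1}\geq W_{L_2}+\kappa I$, and thus $H_m(L_1,\cdot)<H_m(L_2,\cdot)$, a contradiction.

For $n=2$, two separated bodies would define a continuous line field on $\mathbb S^2$. Hence, there are none, in agreement with the uniqueness theorem for surfaces. Corollary~\ref{cor:integral} does hold in this dimension.

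\subsection{Bodies of Revolution}
The phenomenon of Theorem~\ref{thm:main} cannot be seen under the symmetry used in \cite{BHO,MU}. Let two bodies in $\KP$ have a common axis of revolution and the same $m$th mean curvature, and let $\alpha\in[0,\pi]$ be the angle between $z$ and the axis. Denote by $d_0(\alpha)$ the difference of their meridional radii of curvature, and by $d(\alpha)$ that of their remaining radii. Then $(d\sin\alpha)'=d_0\cos\alpha$, and $d\,d_0\leq0$ by the strict monotonicity of $F$. Thus, $(d\sin\alpha)^2$ is non-increasing on $[0,\frac\pi2]$ and non-decreasing on $[\frac\pi2,\pi]$. It vanishes at both poles, so $d\equiv d_0\equiv0$, and the bodies are translates of each other.

\subsection{Further Observations}
We have used only the properties of $F$ that are stated before and in Lemma~\ref{le:limit}. For $s>0$, the function $A\mapsto(\tr A^{-s})^{-1/s}$ has all of them with $m=1$. Hence, for $n\geq3$ and every convex body $K$, the conclusion of Theorem~\ref{thm:main} also holds for the sum of the $s$th powers of the principal curvatures. This includes the squared norm of the second fundamental form.

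We do not know whether the ellipsoid in Theorem~\ref{thm:main} can be replaced by an arbitrary convex body when $m=n-1$. It also remains open to describe the functions $H_m(K,\cdot)$ by necessary and sufficient conditions. By Corollary~\ref{cor:integral}, integral inequalities of the form considered there cannot achieve this.

\end{document}
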